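# The sharp constant in the McGehee–Pigno–Smith inequality and the critical length in Nazarov's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hardy's inequality holds with its classical constant $\pi$ for arbitrary real frequencies. This is the best possible constant in the McGehee–Pigno–Smith inequality. For $1$-separated frequencies on an interval of length $T$, we show that the best lower constant lies between $(T-3)/\pi$ and $\lfloor T\rfloor/\pi$. We also show that the inequality fails at $T=1$, which answers a question left open by Jaming, Kellay and Saba. As $T\downarrow1$, the constant decays at most logarithmically.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$ and $e_\lambda(x)=e(\lambda x)$. Throughout,
$$f(x)=\sum_{k=1}^N a_ke(\lambda_kx),\qquad \lambda_1<\dots<\lambda_N \text{ real},$$
with complex coefficients $a_k=|a_k|u_k$, $|u_k|=1$, not all zero. Let $\mathcal M(g)=\lim_{T\to\infty}\frac1T\int_{-T/2}^{T/2}g$, and put
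$$S(f)=\sum_{k=1}^N\frac{|a_k|}{k+1}.$$
Call $f$ *separated* if $\lambda_{k+1}-\lambda_k\ge1$ for all $k$. Let $\Gamma(T)$ be the largest constant such that
$$\int_{-T/2}^{T/2}|f|\ \ge\ \Gamma(T)\,S(f)\qquad\text{for all $N$ and all separated }f .$$
The notation $X\lesssim Y$ means $X\le CY$ with an absolute constant $C$.

### Previous results

Littlewood's conjecture was proved by Konyagin [Ko] and by McGehee, Pigno and Smith [MPS]. The latter showed that $\mathcal M(|f|)\ge\frac1{30}\sum|a_k|/k$ for integer frequencies. Hudson and Leckband [HL] extended this to real frequencies, and Nazarov [N] proved that $\Gamma(T)>0$ for $T>1$. The main theorem of Jaming, Kellay and Saba [JKS] states:

- (i) $\mathcal M(|f|)\ge\frac1{26}S(f)$;
- (ii) $\mathcal M(|f|)\ge\frac4{\pi^3}\log N$ if all $|a_k|\ge1$, with the constant of Stegeman [S] and Yabuta [Y];
- (iii) $\Gamma(T)\ge T/122$ for $T\ge72$.

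Jaming and Saba [JS] proved $\Gamma(T)\gtrsim(T-1)^{15/2}$ for $1<T\le2$. Whether $\Gamma(1)>0$ is stated as open in [JKS]. To my knowledge these are the best results for general coefficients and frequencies, except that the proof in [JKS] gives $25.2$ in place of $26$.

More is known in special cases of (ii). When all $a_k=1$, Bloom and Green [BG] obtained the asymptotic constant $0.1709\ldots$. A recent preprint of Alsalem [A] obtains the sharp constant $4/\pi^2$ in that case, and shows that the Dirichlet kernel is extremal for large $N$. For consecutive integer frequencies and $|a_k|\ge1$, the preprint [W] shows that the Dirichlet kernel is extremal.

### New results

**Theorem 1.** *For all real frequencies and all complex coefficients,*
$$\mathcal M(|f|)\ \ge\ \frac1\pi\sum_{k=1}^N\frac{|a_k|}{k-\frac12}. \tag{1}$$
*The constant $1/\pi$ is best possible, even if the sum is replaced by $S(f)$. If all $|a_k|\ge1$, then $\mathcal M(|f|)\ge\frac1\pi\log(7N)$ for every $N$.*

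*More generally, let $A(s)=\sum_k|a_k|e^{-(k-1/2)s}$. Then for $0<p<2$,*
$$\int_0^\infty A(s)^p\,ds\ \le\ \frac{\pi}{\sin(\pi p/2)}\,\mathcal M(|f|^p). \tag{2}$$

For consecutive integer frequencies, (1) is the classical Hardy inequality. There is also a sharp form that uses both ends of the spectrum.

**Theorem 2.** *Let $N\ge2$. Let $K$ and $K'$ be the numbers of frequencies at distance less than $(\lambda_N-\lambda_1)/3$ from $\lambda_1$ and from $\lambda_N$, respectively. Then*
$$\mathcal M(|f|)\ \ge\ \frac2{\pi^2}\left(\sum_{k=1}^{K}\frac{|a_k|}{k-\frac12}+\sum_{k=1}^{K'}\frac{|a_{N+1-k}|}{k-\frac12}\right),$$
*and $2/\pi^2$ is best possible. In particular, $\mathcal M(|f|)\ge(4/\pi^2-o(1))\log N$ if all $|a_k|\ge1$ and $K,K'\ge N^{1-o(1)}$.*

**Theorem 3.**

*(a) For every $T>0$,*
$$\frac{T-3}{\pi}\le\Gamma(T)\le\frac{\lfloor T\rfloor}{\pi}.$$
*Moreover, $\Gamma(2)>1/18$.*

*(b) For $0<\varepsilon\le1$,*
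$$\frac1{\log(2/\varepsilon)}\ \lesssim\ \Gamma(1+\varepsilon)\ \lesssim\ \frac1{(\log\log(16/\varepsilon))^{1/3}}.$$

Since $\Gamma$ is nondecreasing, (a) gives $\Gamma(T)\ge T/58$ for all $T\ge2$. In the range $T\ge72$ of (iii), it gives $\Gamma(T)\ge0.3\,T$.

**Theorem 4.** *We have $\Gamma(1)=0$. More precisely, there is a sequence $(\lambda_k)_{k\ge1}$ with $1\le\lambda_{k+1}-\lambda_k\le2$ such that, for every large $N$, some nonzero $f=\sum_{k\le N}a_ke_{\lambda_k}$ satisfies*
$$\int_{-1/2}^{1/2}|f|\ \lesssim\ (\log\log N)^{-1/3}\,S(f).$$

Two things are not settled here. One is the exact rate in Theorem 3(b). The other is the best asymptotic constant in (ii) for unrestricted frequencies and complex coefficients, which now lies in $[1/\pi,\,4/\pi^2]$. For $a_k=1$ and large $N$, the bound in [A] is stronger than the logarithmic bound in Theorem 1.

### Sources of the method

The use of outer functions to exploit the order of the frequencies goes back to [MPS]. The functional $\int\log(1+|f|^2/t^2)$, its integral over $t$, and the associated outer function are used in [A, §2.1]. There they give a logarithmic bound, with an unspecified constant, for nearly integer coefficients. Similar functionals were studied by Klemeš [Kl]. The new ingredient in Theorem 1 is Lemma 5, a sharp lower bound for this functional that holds for arbitrary coefficients.

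We will use the identity
$$\int_0^\infty\log\Big(1+\frac{v^2}{t^2}\Big)\,p\,t^{p-1}\,dt=2v^p\int_0^\infty\frac{t^{p-1}}{1+t^2}\,dt=\frac{\pi v^p}{\sin(\pi p/2)}, \tag{3}$$
valid for $v\ge0$ and $0<p<2$. It follows by scaling and integration by parts.

## 2. Proof of Theorem 1

Suppose first that the $\lambda_k$ are integers. Norms in this section are taken on $\mathbb R/\mathbb Z$. For $t>0$ put
$$J(t)=\int_0^1\log\Big(1+\frac{|f(x)|^2}{t^2}\Big)dx .$$

**Lemma 5.** *For every $s>0$ we have $J(A(s))\ge s$.*

*Proof.* Put $\rho=e^{-s}$ and $t=A(s)=\sum_k|a_k|\rho^{k-1/2}$. The function $U=\log(1+|f|^2/t^2)$ is real and smooth. Define
$$q=\exp\Big(-\sum_{n\ge1}\widehat U(n)e_n\Big).$$
Then $\widehat q(0)=1$, $\widehat q(n)=0$ for $n<0$, and $|q|^2=e^{J(t)-U}$. Hence $|q|^2+|fq|^2/t^2=e^{J(t)}$ pointwise. With $X=\|q-1\|_2$ and $Y=\|fq\|_2/t$, integration gives
$$X^2+Y^2=e^{J(t)}-1. \tag{4}$$

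For each $k$,
$$a_k=\widehat{fq}(\lambda_k)-\sum_{j<k}a_j\,\widehat q(\lambda_k-\lambda_j).$$
Take absolute values, multiply by $\rho^{k-1/2}$, and sum over $k$:
$$t\le\sum_k\rho^{k-1/2}\,|\widehat{fq}(\lambda_k)|+\sum_j|a_j|\rho^{j-1/2}\sum_{k>j}\rho^{k-j}\,|\widehat q(\lambda_k-\lambda_j)| .$$
By Cauchy–Schwarz and Bessel's inequality, the first sum is at most $tY\sqrt\rho/\sqrt{1-\rho^2}$. For fixed $j$, the numbers $\lambda_k-\lambda_j$ with $k>j$ are distinct positive integers. So each inner sum in the second term is at most $X\rho/\sqrt{1-\rho^2}$. Dividing by $t$, we obtain
$$1-\rho^2\le(\sqrt\rho\,Y+\rho X)^2\le(\rho+\rho^2)(X^2+Y^2).$$
Thus $X^2+Y^2\ge1/\rho-1$, and (4) gives $e^{J(t)}\ge1/\rho=e^s$. ∎

The function $J$ is decreasing, so $A(s)>t$ implies $s\le J(A(s))\le J(t)$. Therefore $|\{s>0:A(s)>t\}|\le J(t)$. By (3) and Tonelli's theorem,
$$\int_0^\infty A(s)^p\,ds\le\int_0^\infty J(t)\,p\,t^{p-1}\,dt=\frac\pi{\sin(\pi p/2)}\int_0^1|f|^p .$$
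This is (2) for integer frequencies.

**Real frequencies.** We use the approximation argument of [HL]. By Dirichlet's theorem there are integers $Q_\nu\to\infty$ and $n_{k,\nu}$ with $Q_\nu\lambda_k-n_{k,\nu}\to0$ for each $k$. For large $\nu$ the $n_{k,\nu}$ increase strictly with $k$. Put $f_\nu=\sum a_ke_{n_{k,\nu}}$. Then $f(Q_\nu x)-f_\nu(x)\to0$ uniformly on $[-\frac12,\frac12]$, so $\int_{-1/2}^{1/2}|f_\nu|^p\to\mathcal M(|f|^p)$. This proves (2) in general, and the case $p=1$ is (1).

**The logarithmic bound.** The sequence $\sum_{k\le N}(k-\frac12)^{-1}-\log N$ decreases, because $(N+\frac12)^{-1}<\log(1+\frac1N)$. Its limit is $\gamma+2\log2=1.963\ldots>\log7$, where $\gamma$ is Euler's constant.

**Sharpness.** For $0<\rho<1$, the function $F_\rho(x)=(1-\rho e(x))^{-1}$ is the uniform limit of the sums $\sum_{k\le N}\rho^{k-1}e_{k-1}$. We have $|1-\rho e(x)|^2=(1-\rho)^2+4\rho\sin^2\pi x$. Hence, for fixed $0<\delta\le\frac12$ and $\rho\to1$,
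$$\int_{-\delta}^{\delta}|F_\rho|\sim\frac1\pi\log\frac1{1-\rho},\qquad\sum_{k\ge1}\frac{\rho^{k-1}}{k+1}\sim\log\frac1{1-\rho}. \tag{5}$$
Taking $\delta=\frac12$ completes the proof of Theorem 1. ∎

The same example gives the upper bound in Theorem 3(a). Choose $x_0$ slightly to the left of $-T/2$. Then $[-T/2,T/2]$ contains exactly $\lfloor T\rfloor$ points of $x_0+\mathbb Z$, all in its interior. The functions $F_\rho$ are uniformly bounded away from $\mathbb Z$. Applying (5) to $F_\rho(x-x_0)$ gives $\Gamma(T)\le\lfloor T\rfloor/\pi$.

## 3. Proof of Theorem 2

Let $S_1$ and $S_2$ be the two sums in the statement. We use only the inequality
$$d:=\lambda_{N+1-K'}-\lambda_K>\max(\lambda_K-\lambda_1,\ \lambda_N-\lambda_{N+1-K'}). \tag{6}$$
It is strict, so it persists under the approximation in Section 2. We may therefore assume that the frequencies are integers.

Consider the trigonometric polynomials $g$ on $\mathbb R/\mathbb Z$ with spectrum in $\{\lambda_1,\dots,\lambda_K\}\cup(\lambda_K,\infty)$. By (1), the functional
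$$g\mapsto\frac1\pi\sum_{k\le K}\frac{\overline{u_k}\,\widehat g(\lambda_k)}{k-\frac12}$$
has norm at most $1$ on this subspace of $L^1$. By Hahn–Banach it equals $\int g\overline{F_1}$ for some $F_1$ with $\|F_1\|_\infty\le1$. The spectrum of $F_1$ lies in $(-\infty,\lambda_K]$, and $\int f\overline{F_1}=S_1/\pi$. By reflection there is $F_2$ with $\|F_2\|_\infty\le1$, spectrum in $[\lambda_{N+1-K'},\infty)$, and $\int f\overline{F_2}=S_2/\pi$.

The Fourier series of $\operatorname{sgn}\cos\theta$ shows that the Poisson extension of $(z+w)/|z+w|$ from the torus to the bidisc is
$$\Omega(z,w)=\frac2\pi\sum_{j\ge0}\frac{(-1)^j}{2j+1}\big(z^{j+1}\overline w^{\,j}+w^{j+1}\overline z^{\,j}\big).$$
In particular $|\Omega|\le1$. For $0<\sigma<1$ put $F=\Omega(\sigma F_1,\sigma F_2)$; the series converges uniformly.

For $j\ge1$, the spectrum of $F_1^{j+1}\overline{F_2}^{\,j}$ lies in $(-\infty,\lambda_K-jd]$, which is to the left of $\lambda_1$ by (6). Likewise the spectrum of $F_2^{j+1}\overline{F_1}^{\,j}$ lies to the right of $\lambda_N$. Hence
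$$\int_0^1|f|\ge\Big|\int_0^1 f\overline F\Big|=\frac{2\sigma}{\pi^2}(S_1+S_2).$$
Now let $\sigma\to1$. The constant is sharp because $\int_0^1|\sum_{k\le N}e_k|\sim\frac4{\pi^2}\log N$. ∎

## 4. Finite intervals: proof of Theorem 3(a)

In Sections 4 and 5, $f$ is separated, $T>1$ and $I=[-T/2,T/2]$. Norms are taken on $\mathbb R$, $\widehat g(\xi)=\int g\,e_{-\xi}$, and $H^p$ is the Hardy space of the upper half-plane. We now put
$$J(t)=\int_I\log(1+|f|^2/t^2).$$
This is a continuous decreasing bijection of $(0,\infty)$. Let $\tau$ be its inverse. By (3),
$$\int_0^\infty\tau(s)\,ds=\int_0^\infty J(t)\,dt=\pi\int_I|f|. \tag{7}$$

**Lemma 6.** *For each $t>0$ there is $q\in H^\infty$ such that $|q|\le1$, $r:=q-1\in H^2$, $|fq|\le\min(|f|,t)$ a.e. on $I$, and*
$$\|r\|_2^2+t^{-2}\|fq\|_{L^2(I)}^2=J(t).$$

*Proof.* Let $U=\mathbf 1_I\log(1+|f|^2/t^2)$ and $h(z)=\frac i{2\pi}\int\frac{U(y)}{z-y}\,dy$. Then $h\in H^2$, $\operatorname{Re}h\ge0$, and $\operatorname{Re}h=U/2$ a.e. on $\mathbb R$. Put $q=e^{-h}$. Then $|q|\le1$, and $|q|^2=e^{-U}$ on $\mathbb R$, which gives the bound on $|fq|$.

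Since $\operatorname{Re}h\ge0$, we have $|q-1|\le|h|$ and $|q-1+h|\le|h|^2/2$. So $r\in H^2$ and $q-1+h\in H^1$. Functions in $H^1$ have integral zero, and therefore $\int2\operatorname{Re}(1-q)=\int U=J(t)$. Finally,
$$2\operatorname{Re}(1-q)=|r|^2+1-|q|^2=|r|^2+\mathbf 1_I|fq|^2/t^2 .\qquad∎$$

Define
$$\Delta(x)=\max(2-4|x|,0),\qquad L=T-1,\qquad\chi=\mathbf 1_{[-L/2,L/2]}*\Delta,\qquad\kappa=4/\pi^3 .$$
Then $0\le\chi\le\mathbf 1_I$ and $\int\chi=L$. Since $\Delta''=4\delta_{-1/2}-8\delta_0+4\delta_{1/2}$, the distribution $\chi'''$ is a measure of total variation at most $32$. The next lemma is a form of Bohr's inequality for primitives.

**Lemma 7.** *If $q\in H^\infty$, $|q|\le1$ and $\xi>0$, then $\big|\int\chi\,q\,e_\xi\big|\le\kappa/\xi^3$.*

*Proof.* Replacing $q(z)$ by $q(z+i\delta)$ and letting $\delta\to0$, we may assume that $q$ is holomorphic across $\mathbb R$. The function $F=qe_\xi$ satisfies $|F(x+iy)|\le e^{-2\pi\xi y}$ for $y\geq 0$. Its primitive $-i\int_0^\infty F(z+iv)\,dv$ satisfies the same bound divided by $2\pi\xi$. Iterating, $F$ has a third primitive bounded by $(2\pi\xi)^{-3}$ on $\mathbb R$. Three integrations by parts give the bound $32(2\pi\xi)^{-3}$. ∎

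Taking $q=1$ gives $|\widehat\chi(\xi)|\le\kappa|\xi|^{-3}$. We have $\chi^2\le\chi$, $|\lambda_k-\lambda_j|\ge|k-j|$ and $2\zeta(3)\kappa<\frac13$. Expanding the square therefore yields
$$\Big\|\chi\sum_kz_ke_{\lambda_k}\Big\|_2^2\le B\sum_k|z_k|^2,\qquad B:=L+\tfrac13. \tag{8}$$

For $0<\rho<1$ put
$$\phi_j=\sum_{k\ge j}\rho^{k-1}u_ke_{\lambda_k},\qquad\Phi=\sum_j|a_j|\rho^{j-1},\qquad E=\kappa\sum_j|a_j|\sum_{k\ne j}\frac{\rho^{k-1}}{|k-j|^3},$$
where all indices lie in $\{1,\dots,N\}$. By (8), $\|\chi\phi_j\|_2\le\rho^{j-1}Z$, where $Z=\sqrt{B/(1-\rho^2)}$.

Let $t>0$ and take $q=1+r$ from Lemma 6. For each $j$,
$$\int\chi e_{\lambda_j}q\,\overline{\phi_1}=\int\chi e_{\lambda_j}\overline{\phi_j}+\int\chi e_{\lambda_j}q\,\overline{(\phi_1-\phi_j)}+\int e_{\lambda_j}r\,\chi\overline{\phi_j}.$$
In the first integral on the right, the term $k=j$ equals $L\rho^{j-1}\overline{u_j}$. Each term $k>j$ of the first integral, and each term $k<j$ of the second, has modulus at most $\kappa\rho^{k-1}|k-j|^{-3}$ by Lemma 7. The third integral has modulus at most $\rho^{j-1}Z\|r\|_2$.

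Multiply by $a_j$ and sum over $j$. The left side becomes $\int fq\,\chi\overline{\phi_1}$, whose modulus is at most $Z\|fq\|_{L^2(I)}$. By Cauchy–Schwarz and Lemma 6,
$$L\Phi-E\le Z\big(\|fq\|_{L^2(I)}+\Phi\|r\|_2\big)\le Z\sqrt{J(t)}\,\sqrt{t^2+\Phi^2}.$$
Fix $0<\mu<1$ and choose $t=t(\rho)=\tau\big(\mu^2L^2(1-\rho^2)/B\big)$. Then $Z\sqrt{J(t)}=\mu L$, so
$$\Phi-E/L\le\mu\sqrt{t^2+\Phi^2}. \tag{9}$$

Put $\alpha=\sqrt{1-\mu^2}/\mu$. We claim that
$$t(\rho)\ge\alpha\Big(\Phi-\frac E{(1-\mu)L}\Big). \tag{10}$$
This is clear if $t\ge\alpha\Phi$. Otherwise, convexity in $t$ on $[0,\alpha\Phi]$ gives $\mu\sqrt{t^2+\Phi^2}\le\mu\Phi+(1-\mu)t/\alpha$, and (10) follows from (9).

We integrate (10) against $\rho\,d\rho$. First, $\int_0^1\Phi\,\rho\,d\rho=S(f)$. Next, the ratio $\frac{j+1}{k+1}$ is at most $1$ for $k>j$, and at most $1+\frac{j-k}2$ for $1\le k<j$. Hence
$$\int_0^1E\,\rho\,d\rho\le\kappa\big(2\zeta(3)+\tfrac12\zeta(2)\big)S(f)\le\tfrac5{12}S(f),$$
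since the middle constant is $0.4162\ldots$. By (7) and a change of variable,
$$\pi\int_I|f|\ \ge\ \frac{2\mu^2L^2}B\int_0^1t(\rho)\,\rho\,d\rho\ \ge\ 2\mu\sqrt{1-\mu^2}\;\frac L{L+\frac13}\Big(L-\frac5{12(1-\mu)}\Big)S(f).$$

For $\mu=1/\sqrt2$ we have $\frac5{12(1-\mu)}<\frac53$. The coefficient of $S(f)$ is then at least
$$\frac{L(L-\frac53)}{L+\frac13}\ge L-2=T-3.$$
So $\Gamma(T)\ge(T-3)/\pi$ for $T>1$, and this bound is trivial for $T\le1$. For $T=2$ and $\mu=\frac13$ the coefficient equals $\sqrt2/8$, which exceeds $\pi/18$. The upper bound was proved in Section 2. ∎

## 5. The lower bound in Theorem 3(b)

We use the following theorem of Ingham [I]: *if $f$ is separated, then $|a_k|\le2\int_{-1/2}^{1/2}|f|$ for every $k$.*

By Hahn–Banach, there are therefore functions $H_k$ supported in $[-\frac12,\frac12]$ with $\|H_k\|_\infty\le2$ and $\widehat{H_k}(\lambda_j)=\delta_{jk}$. Let $T=1+\varepsilon$ and $\Delta_\varepsilon(x)=\varepsilon^{-1}\Delta(x/\varepsilon)$, and put $\psi_k=H_k*(e_{\lambda_k}\Delta_\varepsilon)$. Then $\psi_k$ is supported in $I$, and
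$$\|\psi_k\|_\infty\le2,\qquad\widehat{\psi_k}(\lambda_j)=\delta_{jk},\qquad|\widehat{\psi_k}(\xi)|\lesssim\varepsilon^{-2}(1+|\xi-\lambda_k|)^{-2}.$$

In this section $n$ runs through $1,2,4,8,\dots$. Put $G_n=\sum_{k\le\min(n,N)}u_k\psi_k$. By separation, $\|\widehat{G_n}\|_\infty\lesssim\varepsilon^{-2}$. Also $\|\widehat{G_n}\|_1\lesssim\varepsilon^{-2}n$. If $j>2n$ and $k\le n$, then $\lambda_j-\lambda_k\ge j/2$, so $\|\widehat{\psi_k}\|_{L^2(\lambda_j,\infty)}\lesssim\varepsilon^{-2}j^{-3/2}$. Thus, with $D=C\varepsilon^{-2}$ for a suitable absolute constant $C\ge1$,
$$\|G_n\|_\infty\le2n,\qquad\|G_n\|_2\le D\sqrt n,\qquad\|\widehat{G_n}\|_{L^2(\lambda_j,\infty)}\le D\sqrt n\,\min\big(1,(n/j)^{3/2}\big). \tag{11}$$

Put $s_{n,l}=2^l/(144D^2n)$. Apply Lemma 6 with $t=\tau(s_{n,0})$, so that $\|r\|_2\le1/(12D\sqrt n)$. We have
$$\sum_{k\le n}|a_k|=\int f\overline{G_n}=\int fq\,\overline{G_n}-\sum_ja_j\int e_{\lambda_j}r\,\overline{G_n}.$$
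The Fourier transform of $e_{\lambda_j}r$ is supported in $[\lambda_j,\infty)$. Plancherel's theorem and (11) give
$$\frac1n\sum_{k\le n}|a_k|\le V_n+\frac1{12n}\sum_j|a_j|\min\big(1,(n/j)^{3/2}\big),$$
where
$$V_n=\frac1n\int_I\min\big(|f|,\tau(s_{n,0})\big)\,|G_n|.$$
Sum over $n$, using $\sum_{n\ge k}n^{-1}\ge1/k$ and $\sum_nn^{-1}\min(1,(n/j)^{3/2})\le6/j$. This yields
$$\frac12\sum_k\frac{|a_k|}k\le\sum_nV_n. \tag{12}$$

It remains to bound $\sum V_n$. We have $J(\tau(s))=s$, and $\log(1+v)\ge\min(v,1)\log2$ for $v\ge0$. Hence
$$|\{x\in I:|f|>\tau(s)\}|\le\frac s{\log2},\qquad\int_{I\cap\{|f|\le\tau(s)\}}|f|^2\le\frac{s\,\tau(s)^2}{\log2}. \tag{13}$$
Let $\ell$ be the least integer with $2^\ell\ge144D^4$, so that $s_{n,\ell}\ge D^2/n$. Pointwise,
$$\min\big(|f|,\tau(s_{n,0})\big)\le\sum_{l=0}^{\ell-1}\tau(s_{n,l})\mathbf 1_{\{|f|>\tau(s_{n,l+1})\}}+|f|\,\mathbf 1_{\{|f|\le\tau(s_{n,\ell})\}}.$$
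Use $\|G_n\|_\infty\le2n$ on the sum, and Cauchy–Schwarz on the last term. By (11) and (13),
$$V_n\le\frac4{\log2}\sum_{l<\ell}s_{n,l}\,\tau(s_{n,l})+\frac D{\sqrt n}\sqrt{\frac{s_{n,\ell}}{\log2}}\;\tau(s_{n,\ell})\le6\sum_{l=0}^\ell s_{n,l}\,\tau(s_{n,l}).$$
Since $\tau$ decreases, $s\tau(s)\le2\int_{s/2}^s\tau$. For fixed $l$, the intervals $(s_{n,l}/2,\,s_{n,l})$ are disjoint. By (7),
$$\sum_nV_n\le12\pi(\ell+1)\int_I|f|.$$
As $\ell+1\lesssim\log(2/\varepsilon)$, (12) gives $S(f)\lesssim\log(2/\varepsilon)\int_I|f|$. ∎

## 6. Failure at the critical length

In this section norms are taken on $[-\frac12,\frac12]$. We first build a sum that is small on this interval and whose frequencies are slightly too dense. Deleting a thin set of frequencies restores separation. The deleted parts at different scales can then be added in $L^2$, where they cost less than in $L^1$.

**Lemma 8.** *Let $M\ge256$ and $L\ge\log M$ be integers. There is an exponential sum $g$ with the following properties.*

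1. *It has at most $4LM$ frequencies, with consecutive gaps in $[1,2]$.*
2. *The moduli of its coefficients sum to at least $e^{-6}LM$.*
3. *It can be written $g=v-w$, with $\|v\|_1\lesssim(\log M)/L$ and $\|w\|_2^2\lesssim L$.*

*Proof.* Put $\eta=1/\log M<\frac12$ and $P=M-\eta$, and define
$$Q(x)=\prod_{l=1}^{M-1}\Big(1-e\Big(x-\frac{l-M/2}P\Big)\Big)=1+\sum_{i=1}^{M-1}b_i\,e_i(x).$$
We use the variable $y=Px+M/2$. The interval $|x|\le\frac12$ corresponds to $\eta/2\le y\le M-\eta/2$, and
$$|Q(x)|=\prod_{l=1}^{M-1}\Big|2\sin\frac{\pi(y-l)}P\Big|.$$
If $P$ is replaced by $M$, this product becomes $\beta(y):=|\sin\pi y|/|\sin(\pi y/M)|$. We claim that
$$e^{-5}\beta(y)\le|Q(x)|\le e^5\beta(y)\qquad(0\le y\le M). \tag{14}$$

Indeed, $|\theta\cot\theta|\le\pi/(\pi-\theta)$ on $(0,\pi)$. So for $0<d\le M-1$ and $P\le p\le M$,
$$\Big|\frac\partial{\partial p}\log\sin\frac{\pi d}p\Big|\le\frac1{p-d}\le\frac1{P-d}.$$
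For $d=|y-l|$ we have $P-d\ge\min(l,M-l)-\eta\ge\frac12\min(l,M-l)$. For noninteger $y$ it follows that
$$\Big|\log\frac{|Q(x)|}{\beta(y)}\Big|\le\eta\sum_{l=1}^{M-1}\frac2{\min(l,M-l)}\le4\eta\Big(1+\log\frac M2\Big)\le5 .$$
By continuity, (14) holds throughout $[0,M]$. Since $\beta(0)=M$, we deduce
$$\sum_{i=1}^{M-1}|b_i|\ge e^{-5}M-1\ge e^{-6}M. \tag{15}$$

Next take the Jackson kernel
$$W(y)=\frac1{L^3}\Big(\frac{\sin\pi Ly}{\sin\pi y}\Big)^4=\sum_{|m|\le2L-2}c_m\,e(my).$$
Here $c_m\ge0$ and $\sum c_m=W(0)=L$. Also $0\le W(y)\le\min(L,L^{-3}y^{-4})$ for $|y|\le\frac12$. Define
$$w(x)=W(Px+M/2),\qquad v=Qw,\qquad g=v-w .$$

The frequencies of $g$ are $mP+i$, with $|m|\le2L-2$ and $1\le i\le M-1$. Consecutive gaps equal $1$ or $2-\eta$, which proves property 1. The coefficients have moduli $c_m|b_i|$, so property 2 follows from (15).

For property 3, first
$$\|w\|_2^2\le\frac MP\int_0^1W^2\lesssim L.$$
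For $v$, use (14), the symmetry $y\mapsto M-y$, and the bound $\sin(\pi y/M)\ge2y/M$ on $[0,M/2]$:
$$\begin{aligned}\|v\|_1&\lesssim\int_{\eta/2}^{M/2}\frac{|\sin\pi y|}y\,W(y)\,dy\\&\lesssim\int_{\eta/2}^{1/2}W(y)\,dy+\log M\int_{-1/2}^{1/2}|y|\,W(y)\,dy\\&\lesssim\frac1{(\eta L)^3}+\frac{\log M}L.\end{aligned}$$
Since $1/(\eta L)=(\log M)/L\le1$, the lemma follows. ∎

**Proof of Theorem 4.** For $j\ge8$, let $g_j=v_j-w_j$ be given by Lemma 8 with
$$M_j=2^j,\qquad L_j=j\,\big\lceil(\log j)^{1/3}\big\rceil .$$
Choose real numbers $\omega_j$ so that the first frequency of $e_{\omega_{j+1}}g_{j+1}$ exceeds the last frequency of $e_{\omega_j}g_j$ by $1$. Let $(\lambda_k)$ list all these frequencies in increasing order. Its gaps lie in $[1,2]$. Let $N_j$ be the number of frequencies in blocks $8,\dots,j$. Since $L_j$ increases, $N_j+1\le8L_jM_j$.

For large $n$ and signs $\sigma_j=\pm1$, put
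$$f_n=\sum_{j=8}^n\frac{\sigma_j}j\,e_{\omega_j}g_j .$$
Whatever the signs, property 2 gives
$$S(f_n)\ge\sum_{j=8}^n\frac1j\cdot\frac{e^{-6}L_jM_j}{8L_jM_j}\gtrsim\log n .$$
By averaging over all choices of signs, we can choose them so that
$$\Big\|\sum_{j=8}^n\frac{\sigma_j}j\,e_{\omega_j}w_j\Big\|_2^2\le\sum_{j=8}^n\frac{\|w_j\|_2^2}{j^2}\lesssim\sum_{j=8}^n\frac{(\log j)^{1/3}}j\lesssim(\log n)^{4/3}.$$
Moreover,
$$\sum_{j=8}^n\frac{\|v_j\|_1}j\lesssim\sum_{j=8}^n\frac1{j(\log j)^{1/3}}\lesssim(\log n)^{2/3}.$$
Since $\|\cdot\|_1\le\|\cdot\|_2$, we conclude that
$$\|f_n\|_1\lesssim(\log n)^{2/3}\lesssim(\log n)^{-1/3}S(f_n).$$
Given a large $N$, choose $n$ with $N_n\le N<N_{n+1}$, and extend $f_n$ by zero coefficients. Then $\log\log N\lesssim\log n$, and Theorem 4 follows. ∎

**Proof of the upper bound in Theorem 3(b).** By part (a), we may assume that $\varepsilon$ is small. Take $f$ from Theorem 4 with $N=\lfloor\varepsilon^{-1/2}\rfloor$. Since $\sup|f|\le(N+1)S(f)$,
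$$\int_{-(1+\varepsilon)/2}^{(1+\varepsilon)/2}|f|\ \le\ \int_{-1/2}^{1/2}|f|+\varepsilon(N+1)S(f)\ \lesssim\ \big(\log\log(16/\varepsilon)\big)^{-1/3}S(f).\qquad∎$$

## References

[A] A. E. Alsalem, *A proof of the inverse and strong Littlewood conjectures*, arXiv:2612.03970 (2026).

[BG] T. F. Bloom and B. Green, *Remarks on the inverse Littlewood conjecture*, arXiv:2602.16482 (2026).

[HL] S. Hudson and M. Leckband, *Hardy's inequality and fractal measures*, J. Funct. Anal. 108 (1992), 133–160.

[I] A. E. Ingham, *A further note on trigonometrical inequalities*, Proc. Cambridge Philos. Soc. 46 (1950), 535–537.

[JKS] P. Jaming, K. Kellay and C. Saba, *The Littlewood problem and non-harmonic Fourier series*, arXiv:2303.10919 (2023).

[JS] P. Jaming and C. Saba, *From Ingham to Nazarov's inequality: a survey on some trigonometric inequalities*, arXiv:2311.17714 (2023).

[Kl] I. Klemeš, *Finite Toeplitz matrices and sharp Littlewood conjectures*, Algebra i Analiz 13 (2001), no. 1, 39–59.

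[Ko] S. V. Konyagin, *On a problem of Littlewood*, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 243–265.

[MPS] O. C. McGehee, L. Pigno and B. Smith, *Hardy's inequality and the $L^1$ norm of exponential sums*, Ann. of Math. (2) 113 (1981), 613–618.

[N] F. L. Nazarov, *On a proof of the Littlewood conjecture by McGehee, Pigno and Smith*, St. Petersburg Math. J. 7 (1996), 265–275.

[S] J. D. Stegeman, *On the constant in the Littlewood problem*, Math. Ann. 261 (1982), 51–54.

[W] *A weighted $L^1$ lower bound for polynomials*, arXiv:2612.11148 (2026).

[Y] K. Yabuta, *A remark on the Littlewood conjecture*, Bull. Fac. Sci. Ibaraki Univ. Ser. A 14 (1982), 19–21.
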